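\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\HH{\mathcal{H}}
\def\XX{\mathcal{X}}
\def\CC{\mathcal{C}}
\def\Sc{\mathcal{S}}
\def\TT{\mathcal{T}}
\def\Op{\operatorname{Op}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\phi{\varphi}
\def\epsilon{\varepsilon}

\begin{document}
\title[Sums of squares of complex vector fields]{Hypoellipticity of sums of squares of complex vector fields in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The bracket condition does not decide whether a sum of squares of complex vector fields is hypoelliptic. We give a necessary and sufficient condition for arbitrary real analytic complex vector fields in the plane, and prove that there the bracket condition implies analytic hypoellipticity off a discrete set. In every dimension we find the sharp loss of derivatives in the \emph{a priori} estimate.
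\end{abstract}
\maketitle

\section{Introduction}

Kohn \cite{K} discovered that the operator
$$LL^*+(\overline z^kL)^*(\overline z^kL),\qquad L=\partial_z+i\overline z\,\partial_t,$$
is hypoelliptic although it loses many derivatives, and Derridj and Tartakoff \cite{DT} showed that it is analytic hypoelliptic. Behind this example lies a general question: what replaces H\"ormander's theorem \cite{H1} for
$$P=\sum_{j=1}^\ell X_j^*X_j$$
when the vector fields $X_j$ are complex?

We answer this question for all real analytic vector fields in an open set $\Omega\subset\R^2$. Let $Y_i$ run through the real and imaginary parts of the $X_j$, and fix a point $p$. The \emph{type} $q$ is the least integer such that the brackets of the $Y_i$ of length at most $q$ span $\R^2$ at $p$; the fields themselves have length one. The \emph{order} $\nu(f)$ of a function is the least $n\ge0$ such that some $Y_{i_1}\cdots Y_{i_n}f(p)\neq0$. Both may be infinite. Put
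$$W=\sum_{j<k}|\det(X_j,X_k)|^2,\qquad \nu(\nabla W)=\min\{\nu(\partial_1W),\nu(\partial_2W)\}.$$

\begin{theorem}\label{T1}
Let $X_1,\dots,X_\ell$ be real analytic complex vector fields in $\Omega\subset\R^2$. Then $P$ is hypoelliptic in $\Omega$ if and only if at every point the type $q$ is finite and
\begin{equation}\tag{H}
q\ \text{is odd},\qquad\text{or}\qquad \nu(W)<\nu(\nabla W)+q .
\end{equation}
\end{theorem}

For example, take $X_2=y\partial_y$. With $X_1=\partial_x+ix\partial_y$ the brackets of $X_1,X_2$ span $\C^2$, but $P$ is not hypoelliptic. With $X_1=\partial_x+i(x^2-y)\partial_y$ it is.

\begin{theorem}\label{T2}
In the same setting, let $\Omega$ be connected, $W\not\equiv0$, and the type finite everywhere. Then $P$ is analytic hypoelliptic outside a closed discrete subset of $\Omega$.
\end{theorem}

The hypotheses on $W$ and on the type hold whenever the brackets of the $X_j$ span $\C^2$. The exceptional set is described in Lemma \ref{Lreg}. Analytic hypoellipticity can fail at an exceptional point even when (H) holds \cite{BMT}, and we do not determine exactly when it does.

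The \emph{a priori} estimate can be settled in every dimension.

\begin{theorem}\label{T3}
Let $X_j$ be smooth complex vector fields near a compact set $K\subset\R^n$, whose brackets of length at most $r$, $r\ge2$, span $\C^n$ on $K$. Then for every real $s$ and all smooth $v$ supported in $K$,
$$\|v\|_{s-\frac{r-3}2}\lesssim\sum_j\|X_jv\|_s+\|v\|_{s-\frac{r-2}2}.$$
\end{theorem}

For $r=2$ this is Kohn's subelliptic estimate. In his example $r=k+2$, and we recover the estimate used in \cite{K} and \cite{DT}, which is optimal by \cite{K}. Thus the exponent is sharp for every $r$, and Kohn's example is the worst case.

For real fields with analytic coefficients, hypoellipticity is equivalent to the bracket condition, by \cite{H1} and a theorem of Derridj \cite{D}. For complex fields with longer brackets, the earlier results we know concern special classes. Kohn's theorem was extended to models of higher type in \cite{BDKT}. Parenti and Parmeggiani \cite{PP} studied large losses for transversally elliptic operators with symplectic characteristics. Christ \cite{C} showed that the bracket condition does not imply hypoellipticity. The closest work is that of Bove, Mughetti and Tartakoff \cite{BMT} on
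$$BB^*+B^*(y^{2l}+x^{2k})B,\qquad B=D_x+ix^{q-1}D_y,\quad q\ \text{even}.$$
They proved that this operator is hypoelliptic exactly when $k<lq$, and found its Gevrey threshold. Here $W=4x^{2q-2}(y^{2l}+x^{2k})$, and (H) becomes $k<lq$. Theorem \ref{T1} makes no assumption on the characteristic set, which may be singular and of varying type.

When derivatives are lost, ordinary cut-offs produce errors which the estimate cannot absorb. As in \cite{DT}, we therefore use operators built to commute with the vector fields. Ours are convolutions in a first integral, an idea of Baouendi and Treves \cite{BT}. The remaining errors contain derivatives of the coefficients, and the main step, in Section \ref{Skey}, is to show that (H) makes them of lower order. Necessity comes from a formal reduction of Grushin type, as in \cite{PP} and \cite{BMT}. For analyticity we adapt the parameter trick of Angenent, in the localized form of \cite{EPS}.

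\section{The \emph{a priori} estimate}

We prove Theorem \ref{T3}. Cut off the coefficients away from $K$, and write $S^m$ for $S^m_{1/2,1/2}$. By the Calder\'on--Vaillancourt theorem \cite[\S18.6]{H2}, $\Op(b)$ maps $H^\sigma$ to $H^{\sigma-m}$ for $b\in S^m$, with norm bounded by finitely many seminorms. If $p_j$ is the principal symbol of $X_j^*$, then
\begin{equation}\label{leib}
X_j^*\Op(b)=\Op(p_jb+X_j^*b),
\end{equation}
where $X_j^*$ acts on $b$ in the variable $x$.

For $R\ge1$ let $\rho_j=R^{-1}\langle\xi\rangle^{-1/2}p_j$. If $|\alpha|+|\beta|\ge1$, then
$$|\partial_x^\alpha\partial_\xi^\beta\rho_j|\lesssim\langle\xi\rangle^{1/2-|\beta|}\le\langle\xi\rangle^{(|\alpha|-|\beta|)/2},$$
uniformly in $R$. Take $\chi\in C_0^\infty(\C^\ell)$ equal to $1$ near $0$. Then $\chi(\rho)\in S^0$, and
$$b_j=R^{-1}\langle\xi\rangle^{-1/2}(1-\chi(\rho))\,\overline{\rho_j}\,|\rho|^{-2}$$
is $O(1/R)$ in $S^{-1/2}$, with $\sum p_jb_j=1-\chi(\rho)$.

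Let $X_I$ run through the brackets of length at most $r$, and let $p_I$ be the principal symbol of $X_I^*$. Choose $e_I\in S^{-1}_{1,0}$ with $\sum p_Ie_I=1$ for $x$ near $K$ and $|\xi|\ge1$. By \eqref{leib} and its analogue for $X_I$, we have for $x$ near $K$
$$\mathrm{Id}=\sum X_j^*\Op(b_j)+\sum X_I^*\Op(e_I\chi(\rho))+A+A',$$
where $A$ is $O(1/R)$ in $\Op S^0$ and $A'\in\Op S^{-1/2}$.

On the support of $\chi(\rho)$ the symbols $p_j$ satisfy the estimates of $S^{1/2}$. So by \eqref{leib} each $X_j^*$ raises the order of a symbol supported there by only $1/2$, without enlarging its support. Expand each $X_I^*$ into products and keep only the leftmost factor outside. This gives
$$\mathrm{Id}=\sum X_j^*C_j+A+A',\qquad C_j\in\Op S^{(r-3)/2}.$$
Hence $v=\sum C_j^*X_jv+A^*v+A'^*v$ when $v$ is supported in $K$. Take the norm of order $s-(r-3)/2$, and fix $R$ so large that the term $A^*v$ is absorbed. \qed

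\section{Two observations}

From now on the fields are analytic and we work in the plane. A change of coordinates turns Lebesgue measure into $\varrho\,dx\,dy$, and $\varrho P$ is the sum of squares of the fields $\varrho^{1/2}X_j$ for the measure $dx\,dy$. The numbers $q$ and $\nu$ depend only on the module generated by the $X_j$ and $\overline{X_j}$, and (H) is unchanged when $W$ is multiplied by a nonvanishing function. So we may always take adjoints for $dx\,dy$. Let $\XX$ be the module generated by the $X_j$ alone, over complex valued analytic germs.

The first observation is that (H) has a simple meaning in coordinates given by a first integral. If all $X_j$ vanish at $p$, then $q=\infty$, and $P\delta_p=0$ because $P\zeta(p)=0$ for every test function $\zeta$. Otherwise take $X\in\XX$ and coordinates centered at $p$ with $Xx\ne0$. Solve $XZ=0$, $Z(0,y)=y$ by the Cauchy--Kovalevskaya theorem, and use $\Re Z$ as the new $y$. Then $Z=y+i\phi(x,y)$ with $\phi$ real and $\phi(0,y)=0$. The fields
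$$M=Z_y^{-1}\partial_y,\qquad L=\partial_x-i\phi_xM$$
are dual to $dZ,dx$, so they commute, and
\begin{equation}\label{nf1}
L\in\XX,\qquad X_j=a_jL+c_jM .
\end{equation}
In particular $c_jM\in\XX$. We write $c=(c_1,\dots,c_\ell)$.

The $X_j$ and $\overline{X_j}$ generate the same module as $\partial_x$, $\phi_x\partial_y$, $c_j\partial_y$, $\overline{c_j}\partial_y$. Let $q'-1$ be the order of vanishing of $(\phi_x,c)(x,0)$ at $x=0$. If $q'=\infty$, these fields are tangent to $y=0$. Then $q=\infty$, and $P$ annihilates the characteristic function of $\{y>0\}$.

If $q'<\infty$, give $x$ weight $1$ and $y$ weight $q'$. Each generator lowers weights by at most one. The parts which lower them by exactly one are multiples of $\partial_x$ and $x^{q'-1}\partial_y$, and both occur. Since $\partial_y$ is a multiple of a bracket of length $q'$ of these two, it follows that $q=q'$ and that $\nu(f)$ is the least weight in the Taylor series of $f$. In particular \emph{finite type is necessary for hypoellipticity}. If $q=1$, then $P$ is elliptic at $p$.

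Let $2\le q<\infty$. We may arrange that
\begin{equation}\label{nf2}
\phi(0,y)=0,\qquad \phi(x,0)=\beta x^q+O(x^{q+1}),\quad\beta>0 .
\end{equation}
Indeed, $\phi_x$ is a unit times $\det(X,\overline X)$, so $\beta\ne0$ means that this determinant has order $q-1$. If this fails for $X=L$, then some $c_j$ has order $q-1$, and it holds for $X=L+tc_jM$ with a suitable $t\in\C$. We start again with that field. The sign of $\beta$ is adjusted by changing $Z,y$ to $-Z,-y$.

Because $L\in\XX$, the $c_j$ generate the same ideal as the $\det(X_j,X_k)$. Suppose $W\not\equiv0$. Let $\kappa=\min\nu(c_j)\ge q-1$, and let $c^0$ be the part of $c$ of weight $\kappa$. Then $\nu(W)=2\kappa$. Looking at the highest power of $y$, we see that the part of $W$ of weight $2\kappa$ is independent of $y$ exactly when $c^0$ is. Thus (H) is equivalent to
\begin{equation}\tag{H$'$}
q\ \text{is odd},\qquad\text{or}\qquad c^0=\gamma x^\kappa\ \text{ with }\gamma\in\C^\ell\setminus\{0\}.
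\end{equation}

The second observation is that outside a discrete set the fields resemble Kohn's. Call a point \emph{regular} if, in some analytic coordinates centered there, $\XX$ is generated by
\begin{equation}\label{reg}
L=\partial_x-iqx^{q-1}\partial_y\quad\text{and}\quad x^\kappa\partial_y,\qquad \kappa\ge q-1\ge1 .
\end{equation}
Then \eqref{nf1}, \eqref{nf2} and (H$'$) hold with $\phi=x^q$. The points which are regular or elliptic form an open set $\Omega_0$.

\begin{lemma}\label{Lreg}
If $p$ has finite type and $W\not\equiv0$ near $p$, then a punctured neighborhood of $p$ lies in $\Omega_0$.
\end{lemma}

\begin{proof}
We may assume \eqref{nf1} and \eqref{nf2}. The nonelliptic points form the analytic set $\Sigma=\{\phi_x=0,\ c=0\}$, which meets each line $y=\mathrm{const}$ in a finite set. Near $0$, then, $\Sigma\setminus\{0\}$ is a finite union of disjoint arcs with analytic parametrizations through $0$. Along such an arc an analytic function either vanishes identically or has no zeros close to $0$. After shrinking, each arc is therefore a graph $x=g(y)$ along which $\phi_x$ and $c$ vanish to constant finite orders $m-1\ge1$ and $k\ge1$ in $x$.

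At a point of the arc repeat the construction of $Z$, with $X=L$ and with $x-g(y)$ in place of $x$. The ideals $(\phi_x)$ and $(c_1,\dots,c_\ell)$ do not change, being generated by $\det(L,\overline L)$ and by the $\det(L,X_j)$. So now $\phi$ is $x^m$ times a unit. Changing $x$ and, if necessary, the signs of $Z$ and $y$, we get $Z=y+ix^m$. Then $\XX$ is generated by $\partial_x-imx^{m-1}\partial_y$ and $x^k\partial_y$. If $k\ge m-1$, this is \eqref{reg}. Otherwise $\XX$ is generated by $\partial_x$ and $x^k\partial_y$, and \eqref{reg} holds with $q=k+1$.
\end{proof}

\section{Derivatives of the coefficients}\label{Skey}

In this section we assume \eqref{nf1}, \eqref{nf2}, $q\ge 2$, $c\not\equiv0$ and (H$'$). Put
$$\epsilon=\frac1{4(\kappa+1)},\qquad \HH^\sigma=L^2(\R_x;H^\sigma(\R_y)).$$
We say that a compactly supported distribution $v$ has property $(A_\sigma)$ if
$$Lv\in\HH^\sigma\quad\text{and}\quad(M^kc)\,Mv\in\HH^{\sigma-k}\ \text{ for all }k\ge0 .$$

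\begin{proposition}\label{Pkey}
For every integer $N\ge1$ there is a neighborhood $U$ of $0$ with the following property. If $v\in\mathcal E'(U)$, $Mv\in\HH^{-N}$, and $(A_\sigma)$ holds with $\sigma\le N$, then
$$(M^kc)\,Mv\in\HH^{\sigma-k+\epsilon}\quad\text{for all }k\ge1 .$$
\end{proposition}

Only $k\le2N$ needs proof. We shall reduce the statement to inequalities on intervals of the $x$ axis.

An analytic germ $e$ can be written $e=\tilde e(x,Z)$ with $\tilde e(x,z)$ holomorphic, and $\widetilde{Me}=\partial_z\tilde e$. Put
$$d(x,z)=\Im z-\phi(x,\Re z).$$
We work with $|x|\le\delta$ and with $z$ in a disc $D$ about $0$. Given $N$, we choose $\delta$, then $D$, and then $U$ sufficiently small. In particular $|\partial_x^qd|\gtrsim1$ and $|d(\pm\delta,z)|\gtrsim1$.

For $w\in\bigcup_s\HH^s$ with compact support in $U$, define, where $d\ne0$,
$$\CC w(x,z)=\frac1{2\pi i}\int\frac{w(x,y)\,Z_y(x,y)}{Z(x,y)-z}\,dy .$$
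The identity
\begin{equation}\label{div}
Z_yLg=\partial_x(gZ_y)-\partial_y(gZ_x)
\end{equation}
gives $\partial_x\CC w=\CC Lw$, provided $Lw$ also lies in some $\HH^s$.

\begin{lemma}\label{Lcauchy}
Let $\sigma<0$, and let $e$ be $1$ or one of the $M^kc_j$, $k\le 2N$. Then $ew\in\HH^\sigma$ if and only if
$$\int_D\int_{-\delta}^\delta|d|^{-2\sigma-1}\,|\tilde e\,\CC w|^2\,dx\,dA(z)<\infty .$$
\end{lemma}

\begin{proof}
Fix $x$. Terms bounded by $\|w(x,\cdot)\|_s$ for every $s$ are negligible. The difference $\CC(ew)-\tilde e\,\CC w$ has a smooth kernel, so we may take $e=1$. The substitution $z=Z(x,\zeta)$ is biholomorphic, $|d|$ is comparable to $|\Im\zeta|$, and
$$\frac{Z_y(x,y)}{Z(x,y)-Z(x,\zeta)}-\frac1{y-\zeta}$$
is holomorphic in $(y,\zeta)$. So we may take $Z=y$. Away from the support of $w$ we have $|\CC w|\lesssim\|w(x,\cdot)\|_s/|\zeta|$, so we may integrate over the whole strip $|\Im\zeta|<1$. By Plancherel's theorem the integral is then a constant times
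$$\int|\hat w(x,\eta)|^2\int_0^1\theta^{-2\sigma-1}e^{-2\theta|\eta|}\,d\theta\,d\eta,$$
which is comparable to $\|w(x,\cdot)\|_\sigma^2$. All constants are uniform in $x$, and we integrate in $x$.
\end{proof}

By the Weierstrass theorem, a nonzero holomorphic germ in $(x,z)$ is the product of a power of $z$, a unit, and a polynomial in $x$. Norms on polynomials of bounded degree are equivalent. Hence, for intervals $J\subset I$ with $|J|\gtrsim|I|$,
\begin{equation}\label{remez}
\sup_I|e|^2\lesssim\frac1{|J|}\int_J|e|^2\,dx
\end{equation}
when $e=\partial_z^k\tilde c(\cdot,z)$, $k\le2N$, or $e=\phi_x(\cdot,\Re z)$. The constant is independent of $z$.

Fix $z\in D$. For small $h>0$ let $\mathcal I_h$ be the set of components of $\{x:h/2<|d|<4h\}$ which meet $\{h\le|d|\le2h\}$. These intervals do not reach $\pm\delta$. Since $|\partial_x^qd|\gtrsim1$, their number is bounded and
\begin{equation}\label{len}
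|I|\lesssim h^{1/q},\qquad |I|\sup_I|\partial_xd|\lesssim h\qquad(I\in\mathcal I_h).
\end{equation}
The second bound uses \eqref{remez}, which gives $|I|\sup_I|\phi_x|\lesssim\int_I|\phi_x|$, and the fact that $\phi_x$ has at most $q-1$ zeros.

Call $I\in\mathcal I_h$ a \emph{well} if $|d|<3h$ on $I$. Condition (H$'$) is used only in the next lemma.

\begin{lemma}\label{Lwell}
If $h$ is small and $I\in\mathcal I_h$ is a well, then for $k\ge1$, uniformly in $z$ and $h$,
$$\sup_I|\partial_z^k\tilde c(\cdot,z)|\le C_kh^{\epsilon-k}\sup_I|\tilde c(\cdot,z)| .$$
\end{lemma}

\begin{proof}
By Cauchy's inequalities it suffices to prove
\begin{equation}\label{slow}
|\tilde c(x,z')|\lesssim\sup_I|\tilde c(\cdot,z)|\qquad\text{for }x\in I,\ |z'-z|\le h^{1-\epsilon}.
\end{equation}
Put $y=\Re z$. At both ends of $I$ we have $|d|=h/2$, while $|d|\ge h$ at an interior maximum point $x_*$. So $\phi_x(x_*,y)=0$, and \eqref{nf2} gives
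\begin{equation}\label{crit}
|x_*|^{q-1}\lesssim|y|\le|z| .
\end{equation}

\emph{Suppose first that $|z|\le h^{1-2\epsilon}$.} Since $2\epsilon<1/q$, \eqref{len} and \eqref{crit} show that $|x|\lesssim h^{1/q}$ on $I$. There
$$\phi(x,y)=\beta x^q+O(|x|^{q+1}+|xy|)=\beta x^q+o(h).$$
If $q$ were odd, $d$ would differ from a monotone function by $o(h)$. This is impossible, because $d$ has the same value at both ends of $I$ and differs from that value by at least $h/2$ at $x_*$. So $q$ is even, and $c^0=\gamma x^\kappa$.

On $I$ we have $|\phi_x|\lesssim h^{(q-1)/q}$, so $|I|\gtrsim h^{1/q}$. The substitution $z=Z(x,y)$ preserves weighted orders if $z$ has weight $q$. Hence for $x\in I$ and $|z'|\le2h^{1-2\epsilon}$,
$$\tilde c(x,z')=\gamma x^\kappa+O\big(h^{(1-2\epsilon)(\kappa+1)/q}\big)=\gamma x^\kappa+o(h^{\kappa/q}).$$
The left side of \eqref{slow} is thus $O(h^{\kappa/q})$, and the right side is $\gtrsim h^{\kappa/q}$.

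\emph{Suppose next that $|z|>h^{1-2\epsilon}$.} Put $\omega=h^{1-\epsilon}/|z|$. Then $\omega\le h^\epsilon\le1/2$ and $\omega^2\le h/|z|$. We claim that
\begin{equation}\label{wide}
\omega|x|\lesssim|I|\qquad(x\in I).
\end{equation}
This is clear if $|x_*|\le|I|$. Otherwise $|x|\le2|x_*|$ on $I$. By \eqref{crit}, $|\phi_x(x,y)|\lesssim|z|$ for complex $x$ with $|x|\le4|x_*|$, so $|\phi_{xx}|\lesssim|z|/|x_*|$ on $I$. Taylor's formula at $x_*$ gives $h\lesssim|I|^2|z|/|x_*|$. Thus $\omega^2x_*^2\le hx_*^2/|z|\lesssim|I|^2$, which proves \eqref{wide}.

Write each nonzero $\tilde c_j$ as a unit times $z^l\prod_i(x-x_i(z))$. Each root is zero or a convergent Puiseux series. So, continuing it from $z$ to $z'$,
$$|x_i(z')-x_i(z)|\lesssim\omega|x_i(z)|\qquad\text{if }|z'-z|\le\omega|z| .$$
With \eqref{wide}, this gives $|x-x_i(z')|\lesssim|x-x_i(z)|+|I|$ for $x\in I$. Choose $x'\in I$ at distance $\gtrsim|I|$ from all the $x_i(z)$. Then $|x-x_i(z')|\lesssim|x'-x_i(z)|$ for every $i$. Hence $|\tilde c_j(x,z')|\lesssim|\tilde c_j(x',z)|$, and \eqref{slow} follows.
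\end{proof}

\begin{lemma}\label{Lhardy}
There is $h_0>0$ such that, for $1\le k\le2N$, all large $\alpha$, and all functions $F(x)$ which are locally $H^1$ where $d\neq0$,
\begin{multline*}
\int|d|^{\alpha+2k-2\epsilon}|\partial_z^k\tilde c|^2|F|^2dx\\
\lesssim\int\big(|d|^\alpha|\tilde cF|^2+|d|^{\alpha+2}|F'|^2\big)dx+\int_{|d|>h_0}|F|^2dx ,
\end{multline*}
uniformly for $z\in D$. The integrals are taken in $[-\delta,\delta]$.
\end{lemma}

\begin{proof}
Let $e=\partial_z^k\tilde c(\cdot,z)$, let $\|\cdot\|_I$ be the norm of $L^2(I)$, and put
$$S(h)=\sum_{I\in\mathcal I_h}\sup_I|e|^2\,\|F\|_I^2 .$$
For $x,x'\in I$ we have
\begin{equation}\label{poin}
|F(x)|^2\le2|F(x')|^2+2|I|\,\|F'\|_I^2 .
\end{equation}

If $I$ is not a well, then by \eqref{len} $|d|\ge2h$ on an interval $J\subset I$ with $|J|\gtrsim|I|$. This $J$ lies in some $I'\in\mathcal I_{2h}$. Average \eqref{poin} over $x'\in J$ and use \eqref{remez} and \eqref{len}:
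$$\sup_I|e|^2\|F\|_I^2\lesssim\sup_{I'}|e|^2\|F\|_{I'}^2+h^{2/q}\|F'\|_I^2 .$$

If $I$ is a well, average \eqref{poin} over $x'\in I$ with the weight $|\tilde c(x',z)|^2$. By \eqref{remez} and Lemma \ref{Lwell},
$$\sup_I|e|^2\|F\|_I^2\lesssim h^{2\epsilon-2k}\|\tilde cF\|_I^2+h^{2/q}\|F'\|_I^2 .$$
(If the weight vanishes identically, so does $e$, by the same lemma.)

So there are $h_0$ and $C_0$, independent of $\alpha$, such that for $h\le h_0$
$$S(h)\le C_0S(2h)+C_0\int_{h/2<|d|<4h}\big(h^{2\epsilon-2k}|\tilde cF|^2+h^{2/q}|F'|^2\big)dx .$$
Multiply by $h^{\alpha+2k-2\epsilon}$, note that $2k-2\epsilon+2/q\ge2$, and sum over $h=2^{-j}h_0$, $0\le j\le n$. Every $S(h)$ is finite. If $2^\alpha\ge2C_0$, the terms $S(2h)$ are absorbed on the left, except for $S(2h_0)\lesssim\int_{|d|>h_0}|F|^2$. Let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pkey}]
Let $w=Mv$ and take $n$ large. Leibniz' rule gives
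\begin{equation}\label{leib2}
(M^kc)M^nw=\sum_{i=0}^n(-1)^i\binom niM^{n-i}\big((M^{k+i}c)w\big).
\end{equation}
By $(A_\sigma)$ we have $cM^nw\in\HH^{\sigma-n}$ and $LM^nw=M^{n+1}Lv\in\HH^{\sigma-n-1}$. Apply Lemma \ref{Lhardy} to $F=\CC M^nw(\cdot,z)$ with $\alpha=2(n-\sigma)-1$, and integrate over $D$. The right side is finite by Lemma \ref{Lcauchy}. The same lemma then gives
$$(M^kc)M^nw\in\HH^{\sigma-n-k+\epsilon},\qquad 1\le k\le2N.$$

Now argue by descending induction on $k$, the assertion being trivial for $k>2N$. The terms with $i\ge1$ in \eqref{leib2} lie in $\HH^{\sigma-n-k+\epsilon}$, hence so does $M^n((M^kc)w)$. As $M$ is elliptic in $y$, we obtain $(M^kc)w\in\HH^{\sigma-k+\epsilon}$.
\end{proof}

\section{Localization and iteration}

We first treat distributions with compact support.

\begin{proposition}\label{Pglob}
Under the assumptions of Section \ref{Skey}, for every integer $N\ge1$ there is a neighborhood $U_N$ of $0$ with the following property. Suppose that $v,f,h_j$ have compact support in $U_N$, that $v$ and its first derivatives lie in $\HH^{-N}$, and that
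$$Pv=f+\sum X_j^*h_j,\qquad f\in C^\infty,\quad h_j\in\HH^s,\quad s\le N .$$
Then $v$ has property $(A_{s-1/2})$.
\end{proposition}

\begin{proof}
Property $(A_{-N})$ holds. It is enough to show that $(A_\sigma)$ implies $(A_{\sigma+\epsilon/2})$ for $-N\le\sigma\le s-1/2$. Proposition \ref{Pkey} takes care of the terms with $k\ge1$. Since $L$ and the $c_jM$ belong to $\XX$, it remains to show that $g_j=X_jv$, which lies in $\HH^\sigma$, lies in $\HH^{\sigma+\epsilon/2}$.

Multiply $\phi,a_j,c_j$ by a fixed cut-off function of $y$, equal to $1$ near $0$, so that they are defined for all $y$. Write
$$Z(x,y)-Z(x,y')=(y-y')\,\Theta(x,y,y').$$
Since $\phi(0,y)=0$, we have $\Theta=1+O(|x|)$. With $m=2\sigma+\epsilon$ and $0<t\le1$, put
$$b(\zeta)=(1+\zeta^2)^{m/2}(1+t\zeta^2)^{-2N-1},$$
$$Bv(x,y)=\frac1{2\pi}\iint e^{i(y-y')\eta}\,b\Big(\frac\eta\Theta\Big)\frac{Z_y(x,y')}{\Theta}\,v(x,y')\,dy'd\eta .$$
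For small $|x|$ this is a pseudodifferential operator in $y$ of type $(1,0)$, smooth in $x$. Its order is $m$ uniformly in $t$, and $m-4N-2$ for fixed $t$. The commutation relations are
\begin{equation}\label{comm}
[L,B]=[M,B]=0,\qquad [c_j,B]=\sum_{1\le k<n}B_k\circ(M^kc_j)+B_{j,n}',
\end{equation}
for any $n$, where $B_k$ and $B'_{j,n}$ have orders $m-k$ and $m-n$, uniformly in $t$.

To prove the first two relations, multiply $b$ by $e^{-\lambda\zeta^2}$, $\lambda>0$. Rotating the contour in $\zeta=\eta/\Theta$ to the real axis shows that the kernel of $B$ is then $K(Z(x,y)-Z(x,y'))Z_y(x,y')$ with $K$ entire. Such an operator commutes with $M$ by integration by parts, and with $L$ by \eqref{div}. Let $\lambda\to0$. The third relation follows on inserting in the amplitude Taylor's formula
\begin{multline*}
c_j(x,y)-c_j(x,y')\\
=\sum_{1\le k<n}\frac{M^kc_j(x,y')}{k!}(y-y')^k\Theta^k+(y-y')^nr_{j,n}(x,y,y'),
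\end{multline*}
with $r_{j,n}$ smooth, and integrating by parts in $\eta$.

By \eqref{comm},
$$[X_j,B]v=[a_j,B]Lv+[c_j,B]Mv .$$
By Proposition \ref{Pkey}, with $n$ large, this is bounded in $\HH^{\sigma+\epsilon-m}=\HH^{-\sigma}$ uniformly in $t$.

For fixed $t$, $Bv$ and its first derivatives lie in $\HH^N$. So, after mollifying, we may test the equation against $Bv$:
$$\sum_j\big(g_j-h_j,\ Bg_j+[X_j,B]v\big)=(f,Bv).$$
The right side is bounded in $t$. So are the commutator terms, as $g_j-h_j\in\HH^\sigma$. So is $(h_j,Bg_j)$, as $h_j\in\HH^{\sigma+\epsilon}$. Hence $\sum\Re(g_j,Bg_j)\le C$.

The symbol of $B$ is $b(\eta/Z_y)$, modulo a family bounded in $S_{1,0}^{m-1}$. In a sector about the real axis $|\zeta b'/b|\le C_N$. Thus $\Re b(\eta/Z_y)\ge b(\eta)/2$ if $|x|$ is small, depending only on $N$. The square root of $\Re b(\eta/Z_y)-b(\eta)/4$ is then bounded in $S_{1,0}^{m/2}$, which gives G\aa rding's inequality
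$$\Re(g_j,Bg_j)\ge\tfrac14\|b(D_y)^{1/2}g_j\|_{L^2}^2-C\|g_j\|_{\HH^\sigma}^2$$
uniformly in $t$. Letting $t\to0$ we find $g_j\in\HH^{m/2}=\HH^{\sigma+\epsilon/2}$.
\end{proof}

At a regular point we also need a localization of $\partial_y$. Use the coordinates \eqref{reg}, so that $Z=y+ix^q$ and $M=\partial_y$. Every vector field is $V=(Vx)L+(VZ)M$. So $V$ is a smooth combination of the $X_j$ exactly when $x^\kappa$ divides $VZ$.

Take real cut-off functions $\chi(x),\psi(y)$ with small supports, equal to $1$ near $0$, and put
$$\Psi=\chi(x)\sum_{j\le\kappa}\frac{\psi^{(j)}(y)(ix^q)^j}{j!}=\Psi_1+ix^q\Psi_2 .$$
Here $\Psi_1,\Psi_2$ are real and smooth, and equal $1$ and $0$ near the origin. The sum telescopes under $L$, so $x^\kappa$ divides $L\Psi$, and hence every $X_j\Psi$. Our localization of $\partial_y$ is the real vector field
$$T=\Psi_1\partial_y+q^{-1}\Psi_2\,x\partial_x,\qquad TZ=\Psi .$$
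Since $[X_j,T]Z=X_j\Psi-Tc_j$ is divisible by $x^\kappa$, each $[X_j,T]$ is a combination of the $X_k$ with smooth, compactly supported coefficients. Also $T+T^*$ is a function, and
\begin{equation}\label{PT}
PT+T^*P=\sum_j\Big(X_j^*[X_j,T]+[X_j,T]^*X_j+X_j^*(T+T^*)X_j\Big).
\end{equation}

\begin{proof}[Proof of sufficiency in Theorem \ref{T1}]
We may take $\Omega$ connected. Suppose first that $W\not\equiv0$, and let $Pu$ be smooth in an open set, within which we work. In the coordinates of \eqref{nf1}, the wave front set of $u$ lies in the characteristic set of $L$. There $\xi=0$, where $\xi$ is dual to $x$. So for cut-offs of $u$ and of its derivatives, membership in $H^s$ and in $\HH^s$ are equivalent.

Suppose that all $X_ju$ are in $H^s$ near a regular point. Fix $N\ge s$ such that $u\in H^{2-N}$ near that point, and choose $T$ with sufficiently small support in $U_N$. By \eqref{PT},
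$$P(Tu)=-T^*Pu+\sum X_j^*h_j,\qquad h_j\in\HH^s .$$
Proposition \ref{Pglob} gives $X_jTu\in H^{s-1/2}$. Hence $\partial_yX_ju\in H^{s-1/2}$, and so $X_ju\in H^{s+1/2}$, near the point. At elliptic points $u$ is smooth. By induction all $X_ju$ are smooth in $\Omega_0$. At a regular point
\begin{equation}\label{ad}
(\operatorname{ad}L)^\kappa(x^\kappa\partial_y)=\kappa!\,\partial_y,
\end{equation}
so $\partial_yu$ and $Lu$ are smooth. Thus \emph{$P$ is hypoelliptic in $\Omega_0$}. This step uses (H$'$) only at regular points, where it is automatic.

Now center the coordinates at any other point. By Lemma \ref{Lreg}, $u$ is smooth in a punctured neighborhood. For large $N$ take $\chi\in C_0^\infty(U_N)$ with small support, equal to $1$ near $0$. Then $P(\chi u)$ is smooth, and Proposition \ref{Pglob} applies with $h_j=0$ and $s=N$. As $N$ is arbitrary, $Lu$ and all $(M^kc_j)Mu$ are smooth near $0$. The identity
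$$(Le)Mu=L(eMu)-eMLu$$
shows that all $(L^iM^kc_j)Mu$ are smooth too. Some $L^iM^kc_j(0)$ is nonzero, because $c\not\equiv0$. So $Mu$ and $Lu$, and therefore $u$, are smooth.

Finally let $W\equiv0$. Then $c=0$ and $P=L^*AL$ with $A=\sum|a_j|^2>0$. Condition (H) says that the type is odd everywhere, so all zeros of $\phi_x(\cdot,y)$ have finite even order. The symbol of $-iZ_yL$ is $\xi+i(\phi_y\xi-\phi_x\eta)$. Its imaginary part thus has only zeros of finite even order along the null bicharacteristics of its real part. By the theorem of Treves \cite{Tr} (see also \cite[Ch.~XXVII]{H2}), a differential operator of principal type with this property is hypoelliptic, whatever its lower order terms. So $L$, and likewise $L^*$, are hypoelliptic, and so is $P$.
\end{proof}

\section{Singular solutions}

We prove necessity in Theorem \ref{T1}. Points of infinite type have been dealt with. So assume \eqref{nf1} and \eqref{nf2}, with $q$ even, and suppose that either $c\equiv0$ or $c^0$ depends on $y$. In the second case $\kappa\ge q$. Completing the square gives
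$$P=Q+R,\qquad Q=L_1^*AL_1,\qquad R=M^*wM,$$
where
$$A=\sum|a_j|^2,\quad L_1=L+A^{-1}\sum\overline{a_j}c_j\,M,\quad w=A^{-1}\sum_{j<k}|a_jc_k-a_kc_j|^2 .$$
The function $w$ is a positive unit times $W$.

We take the Fourier transform in $y$, so that $\partial_y$ becomes $i\tau$ and $y$ becomes $i\partial_\tau$, and we work in $\tau>0$. For $\mu\in\C$ let $\TT^\mu=\tau^{\mu/q}\C[\log\tau]$. Let $\Sc^\mu$ be the span of the functions $g(\tau)h(\tau^{1/q}x)$ with $g\in\TT^\mu$ and $h\in\Sc(\R)$. We call $\mu$ the degree. The operators $x,y,\partial_x,\partial_y$ change it by $-1,-q,1,q$. Through the Taylor series of its coefficients, every differential operator therefore acts on formal series $\sum_{j\ge0}U_j$ with $U_j\in\Sc^{\mu-j}$. If an operator $S$ lowers degrees, then $I+S$ is invertible on such series.

The leading parts of $L_1$ and $Q$ are
$$L_0=\partial_x+q\beta\tau x^{q-1},\qquad Q_0=A(0)L_0^*L_0 .$$
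Put $e_0=e^{-\beta\tau x^q}\in\Sc^0$. Since $q$ is even, explicit integration shows that $L_0$ maps $\Sc(\R)$ onto itself with kernel $\C e_0$, and that the range of $L_0^*$ consists of the Schwartz functions orthogonal to $e_0$. So $L_0$ has a right inverse $G_1$ of degree $-1$, and there is $G_0$ of degree $-2$ with
$$F=Q_0G_0F+(\Pi_0F)e_0,\qquad \Pi_0F=\int Fe_0\,dx\Big/\int e_0^2\,dx .$$
For formal series $g$ with terms in the spaces $\TT^{\mu-j}$, define
$$Kg=\big(I+G_1(L_1-L_0)\big)^{-1}(ge_0).$$
Let $G$ and $\Pi$ be $G_0$ and $\Pi_0$ composed on the right with $(I+(Q-Q_0)G_0)^{-1}$. Then
$$L_1Kg=0,\qquad F=QGF+(\Pi F)e_0 .$$

If $c\equiv0$, then $R=0$ and $U=K1$ solves $PU=0$. Otherwise $R$ has degree $2q-2\kappa\le0$, and we set $U=(I+GR)^{-1}Kg$. From $U=Kg-GRU$ we get
$$PU=(\mathcal Ag)e_0,\qquad \mathcal A=\Pi R(I+GR)^{-1}K .$$
Let $w^0=\sum_{b\le n}w_bx^{2\kappa-qb}y^b$, $w_n\neq0$, be the part of $w$ of weight $2\kappa$. By assumption $n\ge1$. The leading part of $\mathcal A$ is the ordinary differential operator
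$$\mathcal A_0g=\Pi_0\big(\tau\,w^0(x,i\partial_\tau)(\tau ge_0)\big).$$
Its coefficient of $\partial_\tau^n$ is $i^nw_n\tau^2\Pi_0(x^{2\kappa-qn}e_0)$, which is not zero because $2\kappa-qn$ is even. By homogeneity,
$$\mathcal A_0=\tau^{2-2\kappa/q}\,\pi(\tau\partial_\tau)$$
for a polynomial $\pi$ of degree $n\ge1$. Choose $\mu$ with $\pi(\mu/q)=0$. The operator $\pi(\tau\partial_\tau)$ maps each $\TT^{\mu-j}$ onto itself. So we can solve $\mathcal Ag=0$ term by term, starting with $\tau^{\mu/q}$.

In both cases we have a formal solution of $PU=0$ whose first term is $\tau^{\mu/q}e_0$ for some $\mu$. Sum it asymptotically to $V(\tau^{1/q}x,\tau)$, where $V$ is a symbol in $\tau$ with values in $\Sc(\R)$ which vanishes for $\tau\le1$. Put
$$u(x,y)=\int e^{iy\tau}V(\tau^{1/q}x,\tau)\,d\tau .$$
An integral of this form is $C^k$ once the order of its symbol is less than $-k-1$. Multiplication by $x$ or $y$ lowers that order by at least $1/q$. Taylor's formula for the coefficients of $P$ therefore shows that $Pu$ is smooth near $0$.

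On the other hand, the Fourier transform of $u(0,\cdot)$ is a symbol, so $u(0,\cdot)$ agrees with a Schwartz function outside any neighborhood of $y=0$. That symbol is asymptotic to a nonzero multiple of $\tau^{\mu/q}$, and so does not decay rapidly. Hence $u$ is not smooth at $0$. This completes the proof of Theorem \ref{T1}. \qed

\section{Analyticity}

We prove Theorem \ref{T2}. By Lemma \ref{Lreg} the closed set $\Omega\setminus\Omega_0$ is discrete. So it suffices to consider $Pu=f$, with $f$ analytic, near a regular point. We know that $u$ is smooth there.

Use the coordinates \eqref{reg}, and take $\Psi$ as before, with support in a small rectangle $U$. For small real $\theta$ the map
$$\Phi_\theta(x,y)=\big(x(1+\theta\Psi_2)^{1/q},\ y+\theta\Psi_1\big)$$
is a diffeomorphism of $U$. It is the identity off a compact subset, it is translation by $\theta$ in $y$ near $0$, and $Z\circ\Phi_\theta=Z+\theta\Psi$.

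Let $J_\theta$ be its Jacobian, let $X_j^\theta$ be the pull-back of $X_j$, and put $f_\theta=J_\theta\cdot(f\circ\Phi_\theta)$. Since $X_j$ and $f$ are analytic, all these extend holomorphically to small complex $\theta$, smoothly in $(x,y)$. Moreover
$$(X_j^\theta Z)(1+\theta M\Psi)+\theta(X_j^\theta x)L\Psi=X_j^\theta(Z+\theta\Psi)=c_j\circ\Phi_\theta .$$
Both $L\Psi$ and $c_j\circ\Phi_\theta$ are divisible by $x^\kappa$. Hence $X_j^\theta$ is a combination of $L$ and $x^\kappa\partial_y$ with bounded coefficients which are holomorphic in $\theta$.

Let $\mathcal K$ be the completion of $C_0^\infty(U)$ in the norm $(\|Lv\|_0^2+\|x^\kappa\partial_yv\|_0^2)^{1/2}$. By \eqref{ad},
\begin{equation}\label{weak}
\|\partial_yv\|_{-\kappa}\lesssim\|v\|_{\mathcal K}.
\end{equation}
The forms
$$\mathcal Q_\theta(v,\zeta)=\sum_j\int_U X_j^\theta v\ \overline{X_j^{\bar\theta}\zeta}\ J_\theta\,dx\,dy$$
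are bounded on $\mathcal K$ and holomorphic in $\theta$. They are coercive for $\theta=0$, hence for small $\theta$. The functional
$$\zeta\mapsto(f_\theta,\zeta)-\mathcal Q_\theta(u,\zeta)$$
is also bounded on $\mathcal K$ and holomorphic in $\theta$. For its first term, write $f_\theta$ as the $y$-derivative of a smooth function and use \eqref{weak}. By the Lax--Milgram lemma this functional equals $\mathcal Q_\theta(v_\theta,\cdot)$ for a unique $v_\theta\in\mathcal K$, which is holomorphic in $\theta$.

For real $\theta$, a change of variables gives $\mathcal Q_\theta(u\circ\Phi_\theta,\zeta)=(f_\theta,\zeta)$. Since $u\circ\Phi_\theta-u\in C_0^\infty(U)$, uniqueness shows that $v_\theta=u\circ\Phi_\theta-u$. Near $0$ this is $u(x,y+\theta)-u(x,y)$. Cauchy's inequalities at $\theta=0$ and \eqref{weak} now give, for a fixed cut-off function $\chi$ equal to $1$ near $0$,
$$\|\chi\,\partial_y^{n+1}u\|_{-\kappa}\le C^{n+1}n!,\qquad n\ge1 .$$
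With Ehrenpreis cut-off functions, these bounds exclude every direction with $\eta\ne0$ from the analytic wave front set of $u$ near $0$. That set is contained in the characteristic set of $P$ \cite[Theorem 8.6.1]{H2}, where $\xi=0$. It is therefore empty, and $u$ is analytic near $0$. \qed

\begin{thebibliography}{BDKT}

\bibitem[BT]{BT} M.S. Baouendi and F. Treves, \emph{A property of the functions and distributions annihilated by a locally integrable system of complex vector fields}, Ann. of Math. \textbf{113} (1981), 387--421.

\bibitem[BDKT]{BDKT} A. Bove, M. Derridj, J.J. Kohn and D.S. Tartakoff, \emph{Sums of squares of complex vector fields and (analytic-) hypoellipticity}, Math. Res. Lett. \textbf{13} (2006), 683--701.

\bibitem[BMT]{BMT} A. Bove, M. Mughetti and D.S. Tartakoff, \emph{Hypoellipticity and nonhypoellipticity for sums of squares of complex vector fields}, Anal. PDE \textbf{6} (2013), 371--445.

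\bibitem[C]{C} M. Christ, \emph{A remark on sums of squares of complex vector fields}, preprint, 2005.

\bibitem[D]{D} M. Derridj, \emph{Un probl\`eme aux limites pour une classe d'op\'erateurs du second ordre hypoelliptiques}, Ann. Inst. Fourier \textbf{21} (1971), 99--148.

\bibitem[DT]{DT} M. Derridj and D.S. Tartakoff, \emph{Analyticity and loss of derivatives}, appendix to \cite{K}.

\bibitem[EPS]{EPS} J. Escher, J. Pr\"uss and G. Simonett, \emph{A new approach to the regularity of solutions for parabolic equations}, in Evolution Equations, Lecture Notes in Pure and Appl. Math. \textbf{234}, Dekker, 2003, 167--190.

\bibitem[H1]{H1} L. H\"ormander, \emph{Hypoelliptic second order differential equations}, Acta Math. \textbf{119} (1967), 147--171.

\bibitem[H2]{H2} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I--IV}, Springer, 1983--1985.

\bibitem[K]{K} J.J. Kohn, \emph{Hypoellipticity and loss of derivatives}, Ann. of Math. \textbf{162} (2005), 943--986.

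\bibitem[PP]{PP} C. Parenti and A. Parmeggiani, \emph{On the hypoellipticity with a big loss of derivatives}, Kyushu J. Math. \textbf{59} (2005), 155--230.

\bibitem[Tr]{Tr} F. Treves, \emph{A new method of proof of the subelliptic estimates}, Comm. Pure Appl. Math. \textbf{24} (1971), 71--115.

\end{thebibliography}
\end{document}
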